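# Long time existence for the compressible Euler equations in a periodic medium

Claude

*Autonomous unpublished manuscript*

**Abstract.** In a one-dimensional gas with constant entropy, a localized wave of size $\epsilon$ breaks in a time of order $1/\epsilon$. We prove that every nonconstant periodic entropy profile of bounded variation delays this by a power of $\epsilon$. The lifespan is at least of order $\epsilon^{-6/5}$ for Sobolev data and $\epsilon^{-3/2}|\log\epsilon|^{-2}$ for localized data. We also justify, past the breaking time of the homogeneous gas, the Korteweg–de Vries description of the solitary waves observed by LeVeque and Yong.

## 1. Introduction

Our purpose is to study the lifespan of small solutions of the Euler equations, written in the mass coordinate $x\in\mathbb R$:
$$v_t-u_x=0,\qquad u_t+p_x=0,\qquad v=\mathcal V(x,p).\tag{1.1}$$
Here $v$, $u$ and $p$ are the specific volume, the velocity and the pressure. In the absence of shocks the entropy $S$ depends on $x$ only, and for a polytropic gas $\mathcal V=\exp(S(x)/c_p)\,p^{-1/\gamma}$. We take $S$ periodic and allow it to jump. Longitudinal waves in a layered nonlinear elastic solid obey the same system.

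We perturb a rest state $p=\bar p$, $u=0$. Setting $q=p-\bar p$, $e(x,q)=\mathcal V(x,\bar p)-\mathcal V(x,\bar p+q)$ and $U=(q,u)$, we write (1.1) as
$$\mathcal P(U):=\big(\partial_t e(x,q)+u_x,\ u_t+q_x\big)=0 .\tag{1.2}$$
Let $K=\partial_qe$ and $k(x)=K(x,0)$, so that $k^{-1/2}$ is the acoustic impedance. Our hypotheses are the following.

- **(H1)** The function $e$ is measurable and $1$-periodic in $x$, and smooth in $q$, with $e(x,0)=0$. Moreover $K\ge k_0>0$ and each $\partial_q^jK$, $j\geq0$, is bounded.
- **(H2)** The function $k$ has bounded variation on $[0,1]$ and is not a.e. constant.

All our solutions are small, so (H1) only matters near $q=0$. For a polytropic gas, (H2) says that $S$ is nonconstant and of bounded variation on a period.

System (1.1) contains neither viscosity nor higher order derivatives. Yet computations show that small waves in a periodic medium do not break when they would in a homogeneous one, and that long waves split into solitary waves [16, 12, 13]. To our knowledge it has not been proved that the medium delays the breaking of localized waves. We prove this for all small data and all media satisfying (H1)–(H2). This is our main result (Theorem 4.4 and Corollary 4.5). We do not decide whether such waves break at some later time.

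The starting point is an idea used by Saut, Wang and Xu [21] for a strongly dispersive Boussinesq system. One quasilinearizes the system with time derivatives only, and then obtains the regularity in space from the equations. Related arguments appear in [4, 19]. In our problem $\partial_x$ cannot be applied at all, since the coefficients jump. Time derivatives, on the other hand, yield energies whose growth rate is the sup norm of a few time derivatives of $q$. We show that this rate decays on average, because every spectral band of a nonconstant periodic medium is curved, with a lower bound that is polynomial in the band index.

Section 2 reviews earlier work, and Section 3 is devoted to the linear system. The long time estimates are proved in Section 4. The local existence result they rely on is proved in Section 5. Section 6 treats long waves and the KdV limit.

**Notations.** We write $|\cdot|_p$ for the norm of $L^p(\mathbb R)$, $\langle x\rangle=(1+x^2)^{1/2}$, and $\bar f$ for the mean of a periodic function $f$. The inequality $A\lesssim B$ means $A\le CB$, with $C$ depending only on the medium unless otherwise stated. For $0<\lambda\le1$ we set
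$$[U]_\lambda=\sum_{j=0}^6\lambda^{-j}|\partial_t^jU|_2,\qquad [U]=[U]_1 .$$

## 2. A review of known results

For an isentropic polytropic gas, Lax [15] proved that nonzero compactly supported data $\epsilon\varphi$ lead to gradient blow-up in a time $O(1/\epsilon)$. John [11] extended this to genuinely nonlinear systems near a constant state. For variable entropy, the blow-up criteria of [6, 7] require the initial compression to dominate the variation of the entropy. They do not apply to small perturbations of a fixed periodic profile.

That entropy variations may counteract steepening was suggested by the weakly nonlinear theory of Majda, Rosales and Schonbek [17]. LeVeque and Yong [16] found solitary waves numerically in layered media of variable impedance, and derived dispersive effective equations formally. Ketcheson and LeVeque [12] studied the threshold for shock formation numerically. Ketcheson and Russo [13] gave formal and numerical evidence for large time non-breaking solutions of (1.1).

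On the rigorous side, Temple and Young [23] constructed time-periodic solutions of (1.1) around nonresonant entropy profiles. These are special solutions, not localized in space. A KdV limit was proved in [1] for a periodic Boussinesq model, in which dispersion is built into the equation. For general small localized data, the best lower bound we know for the lifespan of (1.2) is of order $1/\epsilon$. It follows from energy estimates alone.

Two further ingredients are borrowed. The integral representation (3.4) of the quasimomentum goes back to Marchenko and Ostrovskii [18], and it was used to study dispersion for Hill operators in [10, 14, 8]. The use of Strichartz estimates to improve a hyperbolic lifespan is familiar for equations with constant coefficients; see for instance [22].

## 3. Dispersion in the linear system

We assume (H1)–(H2) in this section. The linearization of (1.2) at $U=0$ is
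$$V_t+\mathcal AV=0,\qquad \mathcal A=\mathcal J\partial_x,\qquad \mathcal J(q,u)=(u/k,\,q).\tag{3.1}$$
On $L^2(k\,dx)\times L^2(dx)$, the operator $\mathcal J$ is bounded and self-adjoint, and $\mathcal A$ is skew-adjoint with domain $H^1$. We set $R=(1+\mathcal A)^{-1}$, which maps $L^2$ into $H^1\subset L^\infty$.

### 3.1. The spectral bands

We recall the standard Floquet theory, for which we refer to [5]. Let $\mathfrak h$ be the space of $1$-periodic pairs with the norm of $L^2((0,1),k\,dx)\times L^2(0,1)$. The Bloch transform and its inverse are
$$\hat V(\kappa,x)=\sum_{j\in\mathbb Z}V(x+j)e^{-i\kappa(x+j)},\qquad V(x)=\frac1{2\pi}\int_{-\pi}^{\pi}e^{i\kappa x}\hat V(\kappa,x)\,d\kappa .$$
Up to a constant factor, this transform is unitary onto $L^2((-\pi,\pi);\mathfrak h)$. It turns $\mathcal A$ into $\mathcal A(\kappa)=\mathcal A+i\kappa\mathcal J$.

For $\kappa\notin\pi\mathbb Z$, the eigenvalues of $\mathcal A(\kappa)$ are simple. We denote them by $i\omega_n(\kappa)$, $n\in\mathbb Z\setminus\{0\}$, with $\omega_{-n}=-\omega_n$ and $0<\omega_1<\omega_2<\cdots$. The corresponding orthogonal projectors are $\Pi_n(\kappa)$. The numbers $\omega_n^2$ are the eigenvalues of $-f''=\omega^2kf$ with Floquet multiplier $e^{i\kappa}$. By min–max, $1+|\omega_n|$ is comparable to $|n|$. In estimates we write $n$ for $|n|$.

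Let $\Delta(\omega)$ be half the trace of the monodromy matrix of
$$q_x=i\omega u,\qquad u_x=i\omega kq .\tag{3.2}$$
The function $\Delta$ is entire, even and real on $\mathbb R$, and $\Delta(\omega_n(\kappa))=\cos\kappa$. Each $\omega_n$ is even in $\kappa$, and it is analytic and strictly monotone on $(0,\pi)$. The bands $B_n=\omega_n((0,\pi))$ are the connected components of $\{\omega\in\mathbb R:|\Delta(\omega)|<1\}$.

**Lemma 3.1.** *The following hold on $(0,\pi)$, uniformly in $n$.*

*(i) One has $|\omega_n'|\le C_1:=\|\mathcal J\|$ and $\|\Pi_n'(\kappa)\|\lesssim \operatorname{dist}(\kappa,\pi\mathbb Z)^{-1}$.*

*(ii) The interval $(0,\pi)$ splits into at most two intervals on which $\omega_n'$ is monotone. If $h_n=\sup|\omega_n'|$ and $\Sigma_n=\{0,\pm h_n\}$, then*
$$|\omega_n''|\gtrsim n^{-2}\operatorname{dist}(\omega_n',\Sigma_n)^{1/2}.$$

*Proof.* **Step 1. Bounds on $\Delta$.** If $\omega$ is real and $k$ is smooth, the solutions of (3.2) satisfy $(k|q|^2+|u|^2)_x=k'|q|^2$. The propagator between any two points of $[0,1]$ is therefore bounded independently of $\omega$, in terms of $k_0$, $\sup k$ and the variation of $k$. By mollification this remains true under (H2). Differentiating in $\omega$ with the variation of constants formula, we get
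$$|\Delta|+|\Delta'|+|\Delta''|\lesssim1\quad\text{on }\mathbb R.\tag{3.3}$$

Let $\omega<\tilde\omega$ be consecutive eigenvalues of $-i\mathcal A(\kappa)$. They lie in different bands, so the maximum of $|\Delta|$ on $[\omega,\tilde\omega]$ is at least $1$ and is attained at an interior critical point. By (3.3), $1-|\cos\kappa|\lesssim(\tilde\omega-\omega)^2$. Hence $\tilde\omega-\omega\gtrsim\operatorname{dist}(\kappa,\pi\mathbb Z)$. Since $\mathcal A'(\kappa)=i\mathcal J$, first order perturbation theory gives (i).

**Step 2. The quasimomentum.** For $\operatorname{Im}\omega>0$ the monodromy matrix has determinant one. It has no eigenvalue of modulus one, because the operators $\mathcal A(\kappa)$ are skew-adjoint. So there is an analytic function $Q$ on the upper half-plane with $\cos Q=\Delta$ and $\Gamma:=\operatorname{Im}Q>0$.

The function $\Gamma$ is the logarithm of the spectral radius of the monodromy matrix, so it extends continuously to $\mathbb R$. There it satisfies $\cosh\Gamma=\max(1,|\Delta|)$. The Poisson representation of positive harmonic functions gives a constant $\tau\ge0$ such that
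$$g(\omega):=Q'(\omega)=\tau+\frac1\pi\int_{\mathbb R}\frac{\Gamma(s)}{(s-\omega)^2}\,ds .\tag{3.4}$$
As $\Gamma=0$ on $B_n$, this formula extends analytically across $B_n$, where $Q$ is real. It follows that $g(\omega_n(\kappa))=1/|\omega_n'(\kappa)|$.

We claim that $\Gamma\not\equiv0$ on $\mathbb R$, which is a version of Borg's theorem [3]. Otherwise (3.4) and $\Delta(0)=1$ would give $\Delta(\omega)=\cos\tau\omega$. Iterating (3.2) gives $\Delta=1-\bar k\omega^2/2+O(\omega^3)$. Thus $\tau^2=\bar k$ and $\omega_1(\kappa)^2=\kappa^2/\bar k$. This is the Rayleigh quotient of $e^{i\kappa x}$, which would then be an eigenfunction. That forces $k$ to be constant, contrary to (H2).

**Step 3. A differential inequality.** For $\omega\in B_n$, Step 2 gives
$$g''(\omega)=\frac6\pi\int_{\mathbb R}\frac{\Gamma(s)}{(s-\omega)^4}\,ds\gtrsim n^{-4}.\tag{3.5}$$
Since $|\Delta(\omega)|<1$, (3.3) also gives $\Gamma(s)^2\le2(\cosh\Gamma(s)-1)\lesssim|s-\omega|$. Splitting the integral in (3.4) at $|s-\omega|=\rho$, we obtain
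$$g\lesssim1+\rho^{-1/2}+\rho^2g''\qquad\text{for all }\rho>0.$$
Optimizing in $\rho$ yields $g\lesssim1+(g'')^{1/5}$, hence $g^4\lesssim1+g''$. Together with (3.5), this shows that
$$g''\gtrsim n^{-4}g^4\quad\text{on }B_n.\tag{3.6}$$

**Step 4. Proof of (ii).** The function $g$ is strictly convex on $B_n$, with infimum $g_*=1/h_n$. It is thus monotone on each side of the point of $\overline{B_n}$ at which this infimum is reached. We multiply (3.6) by $|g'|$ and integrate from that point:
$$(g')^2\gtrsim n^{-4}(g^5-g_*^5)\ge n^{-4}g^4(g-g_*).$$
With $h=|\omega_n'|=1/g$, this gives
$$|\omega_n''|=\frac{|g'|}{g^3}\gtrsim n^{-2}\Big(\frac{h(h_n-h)}{h_n}\Big)^{1/2}\gtrsim n^{-2}\min(h,h_n-h)^{1/2}.\qquad\square$$

### 3.2. Decay and Strichartz estimates

**Lemma 3.2.** *For an interval $J\subset(-\pi,\pi)$, let $I_J(t,z)=\int_Je^{i(\kappa z-t\omega_n(\kappa))}d\kappa$. Uniformly in $J$ and $n$,*
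$$\sup_{z\in\mathbb R}|I_J(t,z)|\lesssim n^{4/3}|t|^{-1/3},\qquad t\neq0,\tag{3.7}$$
$$\sup_{x\in\mathbb R}\|I_J(t,x+\cdot)\|_{\ell^4(\mathbb Z)}\lesssim n^{4/3}t^{-1/4}(\log t)^{1/4},\qquad t\ge2.\tag{3.8}$$

*Proof.* By symmetry we may take $J\subset(0,\pi)$ and $t>0$. Let $d=\operatorname{dist}(z/t,\Sigma_n)$ and $\delta>0$. By Lemma 3.1(ii), the set $\{|\omega_n'-z/t|\le\delta\}$ has measure at most
$$Cn^2\int_{|s-z/t|\le\delta}\operatorname{dist}(s,\Sigma_n)^{-1/2}ds\lesssim n^2\delta(\delta+d)^{-1/2}.$$
The rest of $J$ consists of at most four intervals. On each of them the derivative of the phase is monotone and at least $t\delta$ in modulus. Van der Corput's lemma then gives
$$|I_J|\lesssim n^2\delta(\delta+d)^{-1/2}+(t\delta)^{-1}.$$
Optimizing in $\delta$, we find
$$|I_J|\lesssim\min\big(n^{4/3}t^{-1/3},\ n\,t^{-1/2}d^{-1/4}\big).$$
This contains (3.7), and it also shows that $|I_J|^4\lesssim n^{16/3}t^{-1}(1+\operatorname{dist}(z,t\Sigma_n))^{-1}$ for $t\geq2$. We sum this bound over $z\in x+\mathbb Z$ with $|z|\le2C_1t$. For $|z|>2C_1t$, van der Corput's lemma gives $|I_J|\lesssim1/|z|$. This proves (3.8). $\square$

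**Proposition 3.3.** *One has*
$$\|e^{-t\mathcal A}R^2V_0\|_{L^6(\mathbb R;L^\infty)}\lesssim|V_0|_2 .\tag{3.9}$$
*Moreover, for $t\ge0$ and $t_+=t+2$,*
$$\begin{aligned}|e^{-t\mathcal A}R^3V_0|_\infty&\lesssim t_+^{-1/3}\log t_+\ |\langle x\rangle V_0|_2,\\ |e^{-t\mathcal A}R^3V_0|_4&\lesssim t_+^{-1/4}(\log t_+)^{5/4}\,|\langle x\rangle V_0|_2 .\end{aligned}\tag{3.10}$$

*Proof.* For $c\in L^2((-\pi,\pi);\mathfrak h)$, $x\in(0,1)$ and $j\in\mathbb Z$, set
$$\mathcal T_nc\,(t,x+j)=\int_{-\pi}^\pi e^{i(\kappa(x+j)-t\omega_n(\kappa))}c(\kappa,x)\,d\kappa .$$
Then
$$e^{-t\mathcal A}R^sV_0=\sum_n\mathcal T_nc_n,\qquad c_n=(2\pi)^{-1}(1+i\omega_n)^{-s}\Pi_n\hat V_0,$$
and $\mathcal A\mathcal T_nc_n=\mathcal T_n(i\omega_nc_n)$. Let $\|f\|_{(p)}$ be the $\ell^p$ norm of the sequence $\|f\|_{L^2(j,j+1)}$. On each cell we have $\|f\|_{L^\infty}\lesssim n^{1/2}\|f\|_{L^2}+n^{-1/2}\|f_x\|_{L^2}$. Therefore, for $p=4$ and $p=\infty$,
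$$|\mathcal T_nc_n|_p\lesssim n^{1/2}\big(\|\mathcal T_nc_n\|_{(p)}+\|\mathcal T_n(\omega_nc_n/n)\|_{(p)}\big).\tag{3.11}$$

**Proof of (3.9).** Fix $x$. By (3.7), the $TT^*$ argument and the Hardy–Littlewood–Sobolev inequality in $t$,
$$\|\mathcal T_nc\,(t,x+j)\|_{L^6_t\ell^\infty_j}\lesssim n^{2/3}\|c(\cdot,x)\|_{L^2_\kappa}.$$
No regularity of $c$ in $\kappa$ is needed here. We take the $L^2$ norm in $x\in(0,1)$ and use Minkowski's inequality and (3.11), with $s=2$. This gives
$$\|\mathcal T_nc_n\|_{L^6L^\infty}\lesssim n^{-5/6}\|\Pi_n\hat V_0\|_{L^2_\kappa\mathfrak h}.$$
Summing in $n$ with the Cauchy–Schwarz inequality yields (3.9).

**Proof of (3.10).** For $t\le2$ the Sobolev inequality suffices. Let $t\ge2$ and $s=3$, and normalize $|\langle x\rangle V_0|_2=1$. Then $\hat V_0$ is bounded in $H^1((-\pi,\pi);\mathfrak h)$. Let $c$ be either $c_n$ or $\omega_nc_n/n$, and let $J=(\kappa_0,\kappa_1)$ be one of the two components of $\{\operatorname{dist}(\kappa,\pi\mathbb Z)>1/t\}$. By Lemma 3.1(i),
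$$\sup_\kappa\|c\|_{\mathfrak h}\lesssim n^{-3},\qquad\int_J\|\partial_\kappa c\|_{\mathfrak h}\,d\kappa\lesssim n^{-3}\log t .$$
The contribution of $J$ to $\mathcal T_nc$ equals
$$c(\kappa_0,x)\,I_J(t,x+j)+\int_J\partial_\kappa c(\kappa,x)\,I_{(\kappa,\kappa_1)}(t,x+j)\,d\kappa .$$
By Minkowski's inequality, its norm $\|\cdot\|_{(p)}$ is at most $Cn^{-3}\log t$ times the right-hand side of (3.7) if $p=\infty$, or of (3.8) if $p=4$.

The remaining values of $\kappa$ form a set of measure $4/t$. By the Hausdorff–Young and Minkowski inequalities, they contribute $O(n^{-3}t^{-1+1/p})$. We conclude with (3.11), since $\sum n^{1/2+4/3-3}<\infty$. $\square$

## 4. Long time existence

### 4.1. Quasilinearization and energy estimates

Only (H1) is used in this subsection. We allow a source term and consider $\mathcal P(U)=\mathcal G$, with $\partial_t^j\mathcal G\in C(\mathbb R;L^2)$ for $j\le6$.

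**Definition 4.1.** Given an initial value $U_0$, let $U_j$ be the initial value of $\partial_t^jU$, computed recursively from the equations. We say that $U_0$ is *admissible of order $N$* if $U_0,\dots,U_{N-1}\in H^1(\mathbb R)$. In that case $U_N\in L^2(\mathbb R)$.

For an interval $I$, we denote by $\mathcal X(I)$ the space of all $U$ such that $\partial_t^jU\in C(I;H^1)$ for $j\le5$ and $\partial_t^6U\in C(I;L^2)$.

If $e$ is smooth in $x$ and $\mathcal G=0$, every $U_0\in H^N$ is admissible of order $N$. If $e$ is piecewise smooth, admissibility amounts to piecewise regularity and the usual compatibility conditions at the interfaces. Solutions of (1.2) in $\mathcal X$ are Lipschitz in $(t,x)$, so they contain no shocks.

**Proposition 4.2.** *Let $U_0$ be admissible of order $6$ at time $t_0$. Then $\mathcal P(U)=\mathcal G$ has a unique maximal solution $U\in\mathcal X([t_0,t^*))$ with this initial value. If $t^*<\infty$, then $[U(t)]$ is unbounded as $t\to t^*$.*

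The proof is given in Section 5. The next lemma is the quasilinearization in time, stated for the difference of two functions.

**Lemma 4.3.** *Let $I=[t_0,t_1]$, $U\in\mathcal X(I)$ and $V=(\tilde q,\tilde u)\in C^7(I;H^1)$. Set $W=U-V=(r,w)$ and $G=\mathcal P(U)-\mathcal P(V)$, and suppose that $G\in C^6(I;L^2)$. Assume that, on $I$,*
$$m_\lambda:=\sum_{i=1}^7\lambda^{-i}|\partial_t^i\tilde q|_\infty+\sum_{i=1}^3\lambda^{-i}|\partial_t^ir|_\infty\le1 .$$
*Then, uniformly in $0<\lambda\le1$,*
$$[W(t)]_\lambda\lesssim\exp\Big(C\lambda\int_{t_0}^tm_\lambda\Big)\Big([W(t_0)]_\lambda+\int_{t_0}^t[G]_\lambda\Big),\tag{4.1}$$
$$\sum_{i=0}^5\lambda^{-i}|\partial_t^iW|_\infty\lesssim\lambda^{1/2}[W]_\lambda+\lambda^{-1/2}[G]_\lambda .\tag{4.2}$$
*The bound (4.2) for the component $r$ holds without the assumption on $m_\lambda$.*

*Proof.* Let $Z=\lambda^{-1}\partial_t$ and $0\le j\le6$. Applying $Z^j$ to the equations gives
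$$\begin{cases}K(x,q)\,\partial_tZ^jr+\partial_xZ^jw=Z^jG_1-\lambda F_j,\\ \partial_tZ^jw+\partial_xZ^jr=Z^jG_2,\end{cases}\tag{4.3}$$
where
$$F_j=Z^{j+1}\big(e(x,q)-e(x,\tilde q)\big)-K(x,q)Z^{j+1}r .$$

We expand $F_j$ by the chain rule, and apply the mean value theorem to the terms that contain no derivative of $r$. Each resulting term is the product of a bounded function, a factor $Z^ir$ with $0\le i\le j$, and at least one further factor $Z^{l}\tilde q$ or $Z^{l}r$ with $l\ge1$. We choose $Z^ir$ to be the highest derivative of $r$ in the term. The total order is at most $7$, so the other derivatives of $r$ have order at most $3$. Consequently
$$|F_j|_2\lesssim m_\lambda[W]_\lambda,\qquad|\partial_tK(x,q)|_\infty\lesssim\lambda m_\lambda .$$
No $x$-derivative of $K$ has appeared. The energy
$$E=\sum_{j\le6}\int\big(K(x,q)|Z^jr|^2+|Z^jw|^2\big)\,dx$$
is equivalent to $[W]_\lambda^2$. The energy identity (5.2) below gives $E'\lesssim\lambda m_\lambda E+[G]_\lambda E^{1/2}$, and (4.1) follows.

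For $j\le5$, we solve (4.3) for the $x$-derivatives and get $|\partial_xZ^jW|_2\lesssim\lambda[W]_\lambda+[G]_\lambda$. For $r$ this uses only the second equation. We conclude with the inequality $|f|_\infty\lesssim\lambda^{1/2}|f|_2+\lambda^{-1/2}|f_x|_2$. $\square$

### 4.2. The lifespan of small solutions

**Theorem 4.4.** *Assume (H1)–(H2). There are $c,C,\epsilon_0>0$ such that the following holds for $0<\epsilon\le\epsilon_0$.*

*(i) If $U_0$ is admissible of order $6$ and $\sum_{j\le6}|U_j|_2\le\epsilon$, set $T=c\,\epsilon^{-6/5}$.*

*(ii) If $U_0$ is admissible of order $10$ and $\sum_{j\le10}|\langle x\rangle U_j|_2\le\epsilon$, set $T=\epsilon^{-3/2}|\log\epsilon|^{-2}$.*

*In either case, (1.2) has a unique solution $U\in\mathcal X([0,T])$ with initial value $U_0$, and*
$$\sup_{0\le t\le T}\big([U]+|U|_\infty+|U_t|_\infty+|U_x|_\infty\big)\le C\epsilon .\tag{4.4}$$

**Corollary 4.5.** *Consider a polytropic gas whose entropy $S$ is periodic and piecewise smooth. Let $\varphi\in C_c^\infty(\mathbb R;\mathbb R^2)$ be nonzero and supported away from the interfaces. Let $T_\epsilon$ be the lifespan of the solution with data $\epsilon\varphi$. Then, for small $\epsilon$,*
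$$T_\epsilon\le C\epsilon^{-1}\ \text{ if $S$ is constant},\qquad T_\epsilon\ge c\,\epsilon^{-3/2}|\log\epsilon|^{-2}\ \text{ otherwise},$$
*where $c$ and $C$ depend on the medium and on $\varphi$.*

The first assertion is Lax's theorem [15]. The second follows from Theorem 4.4(ii), since all the $U_j$ are $O(\epsilon)$ and supported in $\operatorname{supp}\varphi$.

**Remark 4.1.** The theorem requires no nonresonance condition on the medium and no frequency localization of the data. The variation of $k$ may be arbitrarily large or small.

*Proof of Theorem 4.4.* We compare $U$ with a solution $V$ of the linear system, which will be chosen in Steps 4 and 5.

**Step 1. A criterion for existence.** Let $V=(\tilde q,\tilde u)\in C^7(\mathbb R;H^1)$ solve (3.1), and set $W=U-V=(r,w)$. For $T\ge1$, define
$$\alpha(t)=\sum_{i=0}^7|\partial_t^i\tilde q|_\infty,\qquad\beta(t)=\sum_{i=0}^7|\partial_t^i\tilde q|_4^2,\qquad D=[W(0)]+\int_0^T\beta .$$
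We claim that there is $c_0>0$ with the following property. If
$$\sup_{[0,T]}\alpha\le\frac12,\qquad\int_0^T\alpha\le1,\qquad T^{5/6}D\le c_0,\tag{4.5}$$
then $t^*>T$ and $[W]\lesssim D$ on $[0,T]$.

To prove this, let $m(t)=\sum_{i=0}^3|\partial_t^ir|_\infty$. Since $r_x=-w_t$, we have $m\lesssim[W]$. In particular $m(0)<1/4$ if $c_0$ is small. In Steps 2 and 3 we work on an interval $[0,T']\subset[0,T]\cap[0,t^*)$ on which
$$m\le\frac12,\qquad\int_0^{T'}m\le1 .\tag{4.6}$$

**Step 2. Energy estimate.** Write $e(x,q)=k(x)q+\mathcal N(x,q)$, so that $\mathcal N=O(q^2)$. Then
$$G=-\mathcal P(V)=-(\partial_t\mathcal N(x,\tilde q),0).$$
Every term in the time derivatives of $G$ contains at least two factors $\partial_t^i\tilde q$, so $[G]\lesssim\beta$. Since $m_1\le\alpha+m\leq1$, (4.1) with $\lambda=1$ gives
$$\sup_{[0,T']}[W]\lesssim D .\tag{4.7}$$

**Step 3. Dispersive estimate.** We have
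$$W_t+\mathcal AW=F,\qquad F=-\big(k^{-1}\partial_t\mathcal N(x,\tilde q+r),\,0\big).$$
Expanding as in Lemma 4.3, we find $|\partial_t^jF|_2\lesssim\beta+(\alpha+m)[W]$ for $j\le5$. By (4.5)–(4.7),
$$\sum_{j\le5}\int_0^{T'}|\partial_t^jF|_2\,dt\lesssim D .\tag{4.8}$$

Estimate (3.9) loses two powers of $\mathcal A$. In general $F$ is not in the domain of $\mathcal A$, because its coefficients jump. We therefore use time regularity once more. The equation can be written $W=R(1-\partial_t)W+RF$. Using this identity twice, we get, for $i\le3$,
$$\partial_t^iW=R^2Y_i+R\,\partial_t^iF+R^2(1-\partial_t)\partial_t^iF,\qquad Y_i=(1-\partial_t)^2\partial_t^iW .$$
By (4.8), the last two terms are $O(D)$ in $L^1(0,T';L^\infty)$. Moreover
$$(\partial_t+\mathcal A)Y_i=(1-\partial_t)^2\partial_t^iF,\qquad|Y_i(0)|_2\lesssim D.$$
Duhamel's formula, (3.9) and (4.8) show that $R^2Y_i$ is $O(D)$ in $L^6(0,T';L^\infty)$. By Hölder's inequality in time,
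$$\int_0^{T'}m\lesssim T^{5/6}D .$$

Also $m\lesssim D$ by (4.7). If $c_0$ is small, both bounds in (4.6) are thus improved by a factor two. A continuity argument and Proposition 4.2 prove the claim of Step 1.

**Step 4. Proof of (i).** Take $V=0$. Then $D\le\epsilon$, and (4.5) holds for $T=(c_0/\epsilon)^{6/5}$. Hence $[U]\lesssim\epsilon$ on $[0,T]$.

**Step 5. Proof of (ii).** The datum $U_0$ need not belong to the domain of a high power of $\mathcal A$, so we modify it slightly. Let $P_i$ be the initial value of $(1-\partial_t)^iU$, which is a linear combination of $U_0,\dots,U_i$. We set
$$V(t)=e^{-t\mathcal A}R^{10}P_{10}.$$

Write $q_j,u_j$ for the components of $U_j$. Since $\partial_xq_j=-u_{j+1}$, we have $|q_j|_\infty\lesssim\epsilon$ for $j\le9$. Hence the time derivatives of $F$ of order at most $9$, computed at $t=0$, are $O(\epsilon^2)$ in $L^2$. The equation $U_t+\mathcal AU=F$ then gives $P_i=RP_{i+1}+O(\epsilon^2)$ in $L^2$ for $i\le9$. Iterating, we obtain
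$$P_i=R^{10-i}P_{10}+O(\epsilon^2)=(1-\partial_t)^iV(0)+O(\epsilon^2).$$
Thus $[W(0)]\lesssim\epsilon^2$.

The commutator $[\mathcal A,x]=\mathcal J$ is bounded. So $R$ and $\mathcal AR=1-R$ are bounded for the norm $|\langle x\rangle\cdot|_2$. For $i\le7$ we may therefore apply (3.10) to
$$\partial_t^iV=e^{-t\mathcal A}R^3(-\mathcal AR)^iR^{7-i}P_{10}.$$
For $T\ge2$ this gives $\alpha\lesssim\epsilon$ and
$$\int_0^T\alpha\lesssim\epsilon T^{2/3}\log T,\qquad D\lesssim\epsilon^2T^{1/2}(\log T)^{5/2}.$$
With $T=\epsilon^{-3/2}|\log\epsilon|^{-2}$ we find
$$\int_0^T\alpha\lesssim|\log\epsilon|^{-1/3},\qquad T^{5/6}D\lesssim|\log\epsilon|^{-1/6},\qquad D=o(\epsilon).$$
Hence (4.5) holds for small $\epsilon$, and $[U]\le[V]+[W]\lesssim\epsilon$ on $[0,T]$.

In both cases, the remaining bounds in (4.4) follow from (4.2) with $V=0$ and from the equations. $\square$

## 5. Existence proof for Proposition 4.2

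We take $t_0=0$.

**Step 1. The linear problem.** Suppose that $a\ge k_0$ and $a,a_t\in L^\infty((0,\delta)\times\mathbb R)$. Let $f\in L^1(0,\delta;L^2)$ and $Y(0)\in L^2$. Then the system
$$a\,\partial_tY^1+\partial_xY^2=f^1,\qquad\partial_tY^2+\partial_xY^1=f^2\tag{5.1}$$
has a unique solution in $L^\infty(0,\delta;L^2)$. This solution is continuous with values in $L^2$, and
$$\frac d{dt}\int\big(a|Y^1|^2+|Y^2|^2\big)=\int a_t|Y^1|^2+2\int f\cdot Y .\tag{5.2}$$
This is Friedrichs' classical argument [9]. For existence, one replaces $\partial_x$ by bounded skew-adjoint approximations and passes to the weak limit. For the other assertions, one mollifies in $t$. The mollified solution is $H^1$ in $x$ by the equations, and the commutator tends to zero because $a$ is Lipschitz in $t$.

**Step 2. A fixed point for the highest derivative.** For $Y\in L^\infty(0,\delta;L^2)$, let $U^Y=(q,u)$ be defined by $\partial_t^6U^Y=Y$ and $\partial_t^jU^Y(0)=U_j$ for $j\le5$. Let $\mathcal B$ be the set of all $Y$ such that
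$$\|Y\|_{L^\infty L^2}\le M_1,\qquad\|\partial_x\partial_t^5U^Y\|_{L^\infty L^2}\le M_2 .$$
This set is convex, weak-$*$ compact and metrizable, and it contains $0$ if $M_2$ is large. If $\delta$ is small in terms of $M_1$, $M_2$ and the data, then
$$\|\partial_t^jU^Y\|_{L^\infty H^1}\le\|U_j\|_{H^1}+1,\qquad j\le4.$$

The chain rule gives $\partial_t^7e(x,q)=K(x,q)\partial_t^7q+H$. Each term of $H$ contains derivatives of $q$ of order at most $6$, and at most one of them has order greater than $3$. Hence $|H|_2\le C(1+M_1)$, where $C$ depends only on the data. We define $\Phi(Y)=\tilde Y$ to be the solution of (5.1) with
$$a=K(x,q),\qquad f=\partial_t^6\mathcal G-(H,0),\qquad\tilde Y(0)=U_6 .$$

By (5.2), $\|\tilde Y\|_{L^\infty L^2}\le M_1$ if $M_1$ is large and $\delta$ is small. Integrating (5.1) in time gives
$$\partial_x\int_0^t\tilde Y^2=-\big[a\tilde Y^1\big]_0^t+\int_0^t(a_t\tilde Y^1+f^1),\qquad\partial_x\int_0^t\tilde Y^1=-\big[\tilde Y^2\big]_0^t+\int_0^tf^2 .\tag{5.3}$$
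So $\tilde Y\in\mathcal B$ if we choose $M_2$ large in terms of $M_1$ and the data, and then $\delta$ small.

Suppose that $Y_\nu\to Y$ weak-$*$ in $\mathcal B$. By the Arzelà–Ascoli theorem, $\partial_t^jq_\nu$ converges locally uniformly for $j\le3$. Thus $a_\nu$ and $\partial_ta_\nu$ converge locally uniformly, and $H_\nu$ converges weakly. By uniqueness for (5.1), $\Phi(Y_\nu)\to\Phi(Y)$ weak-$*$. The Schauder–Tychonoff theorem now provides a fixed point $Y$.

By Step 1 and (5.3), $U=U^Y$ belongs to $\mathcal X([0,\delta])$. It satisfies $\partial_t^6(\mathcal P(U)-\mathcal G)=0$. The time derivatives of $\mathcal P(U)-\mathcal G$ of order at most $5$ vanish at $t=0$, by the definition of the $U_j$. Hence $\mathcal P(U)=\mathcal G$.

**Step 3. Uniqueness and continuation.** The difference $(r,w)$ of two solutions $(q,u)$ and $(\tilde q,\tilde u)$ solves (5.1) with $a=K(x,q)$ and
$$f=\big((K(x,\tilde q)-K(x,q))\,\tilde q_t,\ 0\big).$$
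It vanishes by (5.2) and Gronwall's lemma.

The time $\delta$ depends only on bounds for $\mathcal G$, $|U_6|_2$ and $\|U_j\|_{H^1}$, $j\le5$. Along a solution, the second equation bounds $\|\partial_t^jq\|_{H^1}$ for $j\le5$ in terms of $[U]$ and $\mathcal G$. The first equation then bounds $\|\partial_t^ju\|_{H^1}$. So the solution can be continued as long as $[U]$ stays bounded. $\square$

## 6. An extension: long waves and the KdV equation

We now consider waves of amplitude $\lambda^2$ and length $1/\lambda$, with $\lambda\ll1$. In a homogeneous gas they break in a time of order $\lambda^{-3}$. Bounded variation of $k$ is not needed in this section.

Rescaling $t$, $u$ and $e$, we may assume that $\bar k=1$. Let $b(x)=\frac12\partial_qK(x,0)$. Let $\theta$ and $\chi$ be the periodic functions of mean zero with $\theta'=k-1$ and $\chi'=\theta$. The effective equation is
$$2A_\tau+\overline{\theta^2}\,A_{\xi\xi\xi}-\bar b\,(A^2)_\xi=0,\qquad\xi=\lambda(x-t),\quad\tau=\lambda^3t .\tag{6.1}$$
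Its dispersion coefficient $\overline{\theta^2}$ is positive exactly when $k$ is not constant. In that case, data in $H^\infty(\mathbb R)$ give global solutions that are bounded in every $H^s$, uniformly in $\tau\in\mathbb R$, by the conservation laws of KdV [2].

Fix such a solution $A$. Let $B=\frac12\big(\bar bA^2-\overline{\theta^2}A_{\xi\xi}\big)$, so that $B_\xi=A_\tau$. We define $V=(\tilde q,\tilde u)$ by
$$\begin{aligned}\tilde q&=\lambda^2A+\lambda^4\chi A_{\xi\xi}+\lambda^5q^\sharp,\\ \tilde u&=\lambda^2A+\lambda^3\theta A_\xi+\lambda^4(B-\chi A_{\xi\xi})+\lambda^5u^\sharp .\end{aligned}$$
Here $q^\sharp(x,\xi,\tau)$ and $u^\sharp(x,\xi,\tau)$ are periodic in $x$ with mean zero, and solve, at fixed $(\xi,\tau)$,
$$\partial_xq^\sharp=-2\chi A_{\xi\xi\xi},\qquad\partial_xu^\sharp=-(k+1)A_\tau+(k+1)\chi A_{\xi\xi\xi}+b\,(A^2)_\xi .\tag{6.2}$$
Both right-hand sides have mean zero. For the second one, this follows from (6.1) and the identity $\overline{k\chi}=\overline{\theta'\chi}=-\overline{\theta^2}$.

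**Theorem 6.1.** *Assume (H1), and suppose that $k$ is not a.e. constant and $\bar k=1$. Let $A$ and $V$ be as above, and let $M\ge1$. There are $c,C,\lambda_0>0$ such that the following holds for $0<\lambda\le\lambda_0$.*

*(i) There exist data $U_0$, admissible of order $6$ for (1.2), such that*
$$\sum_{j\le6}\lambda^{-j}|U_j-\partial_t^jV(0)|_2\le M\lambda^{5/2}.\tag{6.3}$$

*(ii) For all such data, the solution of (1.2) exists for $0\le t\le c\lambda^{-3}|\log\lambda|$. On this interval $|U_t|_\infty+|U_x|_\infty\le C\lambda^3$, and*
$$\sup_x\big|U(t,x)-\lambda^2A(\lambda(x-t),\lambda^3t)\,(1,1)\big|\le C\lambda^3e^{C\lambda^3t}\le C\lambda^{11/4}.$$

**Remark 6.1.** One may take for $A$ any multisoliton of (6.1). We then obtain exact shock-free solutions of (1.1) in which solitary waves propagate, collide and separate, as in the computations of [16, 13]. For a polytropic gas $\bar b<0$, so these are compression waves.

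*Proof.* The constants may depend on $A$ and $M$.

**Step 1. The residual.** We insert $V$ in $\mathcal P$, using $e=kq+bq^2+O(q^3)$. The terms of order $\lambda^3$ are
$$\big((1-k+\theta')A_\xi,\ 0\big),$$
and those of order $\lambda^4$ are $(\theta-\chi')A_{\xi\xi}\,(1,-1)$. Both vanish. The two components of the term of order $\lambda^5$ are
$$kA_\tau+B_\xi-(k+1)\chi A_{\xi\xi\xi}-b(A^2)_\xi+\partial_xu^\sharp,\qquad A_\tau-B_\xi+2\chi A_{\xi\xi\xi}+\partial_xq^\sharp .$$
They vanish by (6.2), since $B_\xi=A_\tau$.

Every remaining term is $\lambda^6$ times a bounded coefficient times a product of derivatives of $A$. Each time derivative brings a factor $\lambda$, and the $L^2$ norm in $x$ costs $\lambda^{-1/2}$. Hence, uniformly in $t\in\mathbb R$,
$$[\mathcal P(V)]_\lambda\lesssim\lambda^{11/2},\qquad\sum_{i\le7}\lambda^{-i}|\partial_t^i\tilde q|_\infty\lesssim\lambda^2 .$$

**Step 2. Proof of (ii).** Let $W=U-V$ and $G=-\mathcal P(V)$. As long as $[W]_\lambda\le\lambda^2$, the bound (4.2) for $r$ gives $m_\lambda\lesssim\lambda^2$. Then (4.1) yields
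$$[W(t)]_\lambda\le Ce^{C\lambda^3t}\big(\lambda^{5/2}+t\lambda^{11/2}\big)\le C'\lambda^{5/2}e^{C'\lambda^3t}.$$
If $C'\lambda^3t\le\frac14|\log\lambda|$ and $\lambda$ is small, this is less than $\lambda^2/2$. By continuity and Proposition 4.2, the solution exists on this interval. The pointwise bounds follow from (4.2), the form of $V$ and the equations.

**Step 3. Proof of (i).** Let $\zeta$ be a smooth function, equal to $0$ near $(-\infty,-1]$ and to $1$ near $[0,\infty)$. We solve
$$\mathcal P(U)=(1-\zeta(\lambda t))\,\mathcal P(V),\qquad U(-1/\lambda)=V(-1/\lambda).$$
This datum is admissible, and $[W(-1/\lambda)]_\lambda=0$. Here $G=-\zeta(\lambda t)\mathcal P(V)$ again satisfies $[G]_\lambda\lesssim\lambda^{11/2}$. The argument of Step 2 shows that $U$ exists up to $t=0$, with $[W(0)]_\lambda\lesssim\lambda^{9/2}$. The source term vanishes near $t=0$. So $U(0)$ is admissible for (1.2), and it satisfies (6.3) for small $\lambda$. $\square$

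## 7. Concluding remarks

1. We do not claim that the exponents $6/5$ and $3/2$ are optimal. They come from the decay rate $t^{-1/3}$ at the inflection points of the bands. Improving on them would seem to require an analysis of the three-wave resonances between bands, for instance by normal forms [20]. Whether sufficiently small localized waves ever break remains open.

2. The bounded variation of $k$ enters only through (3.3). We do not know whether the gain of a power of $\epsilon$ in Theorem 4.4 persists in every nonconstant periodic medium that is merely bounded and measurable.

## References

[1] R. Bauer, W.-P. Düll, G. Schneider, *The Korteweg–de Vries, Burgers and Whitham limits for a spatially periodic Boussinesq model*, Proc. Roy. Soc. Edinburgh Sect. A 149 (2019).

[2] J. L. Bona, R. Smith, *The initial-value problem for the Korteweg–de Vries equation*, Philos. Trans. Roy. Soc. London Ser. A 278 (1975).

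[3] G. Borg, *Eine Umkehrung der Sturm–Liouvilleschen Eigenwertaufgabe*, Acta Math. 78 (1946).

[4] D. Bresch, G. Métivier, *Anelastic limits for Euler-type systems*, Appl. Math. Res. Express (2010).

[5] B. M. Brown, M. S. P. Eastham, K. M. Schmidt, *Periodic Differential Operators*, Birkhäuser, 2013.

[6] G. Chen, R. Pan, S. Zhu, *Singularity formation for the compressible Euler equations*, SIAM J. Math. Anal. 49 (2017).

[7] G. Chen, R. Young, Q. Zhang, *Shock formation in the compressible Euler equations and related systems*, J. Hyperbolic Differ. Equ. 10 (2013).

[8] S. Cuccagna, *Dispersion for Schrödinger equation with periodic potential in 1D*, Comm. Partial Differential Equations 33 (2008).

[9] K. O. Friedrichs, *Symmetric hyperbolic linear differential equations*, Comm. Pure Appl. Math. 7 (1954).

[10] N. E. Firsova, *On the time decay of a wave packet in a one-dimensional finite band periodic lattice*, J. Math. Phys. 37 (1996).

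[11] F. John, *Formation of singularities in one-dimensional nonlinear wave propagation*, Comm. Pure Appl. Math. 27 (1974).

[12] D. I. Ketcheson, R. J. LeVeque, *Shock dynamics in layered periodic media*, Commun. Math. Sci. 10 (2012).

[13] D. I. Ketcheson, G. Russo, *Solitary wave formation in the compressible Euler equations*, preprint (2024).

[14] E. Korotyaev, *The propagation of the waves in periodic media at large time*, Asymptotic Anal. 15 (1997).

[15] P. D. Lax, *Development of singularities of solutions of nonlinear hyperbolic partial differential equations*, J. Math. Phys. 5 (1964).

[16] R. J. LeVeque, D. H. Yong, *Solitary waves in layered nonlinear media*, SIAM J. Appl. Math. 63 (2003).

[17] A. Majda, R. Rosales, M. Schonbek, *A canonical system of integrodifferential equations arising in resonant nonlinear acoustics*, Stud. Appl. Math. 79 (1988).

[18] V. A. Marchenko, I. V. Ostrovskii, *A characterization of the spectrum of the Hill operator*, Mat. Sb. 97 (1975).

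[19] B. Mésognon-Gireau, *The Cauchy problem on large time for the water waves equations with large topography variations*, arXiv:1407.4369.

[20] J. Shatah, *Normal forms and quadratic nonlinear Klein–Gordon equations*, Comm. Pure Appl. Math. 38 (1985).

[21] J.-C. Saut, C. Wang, L. Xu, *The Cauchy problem on large time for surface-waves-type Boussinesq systems II*, SIAM J. Math. Anal. 49 (2017).

[22] A. Tesfahun, S. Selberg, *Improved existence time for a capillary-gravity Boussinesq system*, arXiv:2609.39891.

[23] B. Temple, R. Young, *The nonlinear theory of sound*, preprint (2023).
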